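\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\TP}{\ensuremath{\mathrm{TP}_2}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Cov}{Cov}

\title[Uniqueness under partial confinement]{Uniqueness and Nondegeneracy at All Frequencies for Partially Confined Nonlinear Schr\"odinger Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

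\begin{abstract}
We consider the equation
$$
-\Delta u+|y|^2u+\lambda u=u^{p-1},\qquad (y,z)\in\R^d\times\R^m,\qquad N=d+m,
$$
with a Sobolev-subcritical power. For every frequency $\lambda>-d$ we prove that the ground state is unique and nondegenerate modulo translations in $z$. The ground states form a $C^1$ curve, and this curve is an entire connected component of the set of centered positive solutions. There is no other positive solution if $\min\{d,m\}=1$, if $p\ge3$, if $p\le2+4/N$, or if $\lambda\ge0$. In particular, positive solutions are completely classified for $N\le4$. Uniqueness was previously known only near the two ends of the frequency interval. We also prove that the mass is strictly monotone along the whole curve when $p\le2+4/N$ or $p\ge2+4/m$, which gives uniqueness of positive normalized solutions and decides orbital stability at both mass-critical powers.

Since the solutions depend on two radial variables, Sturm oscillation theory does not apply. We replace it by total positivity in $(|y|,|z|)$ and the FKG inequality, together with a comparison principle for the nonlinear heat flow.
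\end{abstract}

\maketitle

\section{Introduction}

Let $d,m\ge1$, $N=d+m$, and $x=(y,z)\in\R^d\times\R^m$. Fix $2<p<2_N^*$, where $2_N^*=2N/(N-2)$ for $N\ge3$ and $2_2^*=\infty$. This paper concerns the problem
\begin{equation}\label{E:main}
-\Delta u+|y|^2u+\lambda u=u^{p-1},\qquad 0<u\in X:=\{v\in H^1(\R^N):|y|v\in L^2(\R^N)\}.
\end{equation}
Its solutions are the profiles of standing waves in a trap that acts on $d$ of the $N$ directions. For $N=3$ and $p=4$ they describe cigar-shaped ($d=2$) and disk-shaped ($d=1$) attractive condensates. The spectrum of $H:=-\Delta+|y|^2$ is $[d,\infty)$, and \eqref{E:main} is solvable exactly when $\lambda>-d$ \cite{CWZZ}.

For $(d,m)=(2,1)$, Bellazzini, Boussa\"id, Jeanjean and Visciglia \cite{BBJV} constructed stable solutions of small prescribed mass, and a second solution was found in \cite{WeiWu,JS}. In the same geometry, Hong and Jin \cite{HJ} proved uniqueness in the regime of dimension reduction, and Song and Hajaiej \cite{SH} proved uniqueness and nondegeneracy of ground states for $\lambda$ near $-d$ and for $\lambda$ large. Chen, Wang, Zhang and Zhong \cite{CWZZ} showed that every positive solution is radial in $y$ and, after a translation, in $z$. They list uniqueness and nondegeneracy for $\lambda>-d$ as an open problem \cite[Remark~1.4]{CWZZ}.

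The closest work is that of Zhong \cite{Z}. For a class of nonlinearities satisfying a zero-mass Liouville condition, \cite[Theorem~2.8]{Z} produces a connected set of solutions whose frequencies cover $(-d,\infty)$. Uniqueness, nondegeneracy and the slope of the mass are obtained near the two ends. The shape of the continuum in between, the existence of other components, and stability at the mass-critical powers are left undetermined there.

We sharpen this theorem for pure powers, with no Liouville hypothesis. We prove:
\begin{enumerate}[label=(\roman*)]
\item for all $d$, $m$, $p$ and $\lambda$, the ground state is unique and nondegenerate, and the continuum is the $C^1$ graph formed by the ground states (Theorem~\ref{T:branch});
\item there is no other positive solution if $N\le4$, and in every dimension if $\min\{d,m\}=1$, $p\ge3$, $p\le2+4/N$, or $\lambda\ge0$ (Theorem~\ref{T:all});
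\item the mass has positive derivative at every frequency if $p\le2+4/N$, and negative derivative at every frequency if $p\ge2+4/m$ (Theorem~\ref{T:mass}).
\end{enumerate}
One range of parameters, which requires $N\ge5$, is not covered by (ii); see Remark~\ref{R:left}. We do not treat the general nonlinearities of \cite{Z}. For sums of two powers, uniqueness can fail already without a trap \cite{DdPG}.

When the potential is radial, uniqueness is a question about an ordinary differential equation; see \cite{Kwong,HO,SW}. For nonradial problems, the principal nonperturbative results concern the Lane--Emden equation, without potential, in planar domains \cite{Lin,DGP,CLPZZ,BCDT}. Our method is different and uses no planar topology.

Here is an outline. Put $r=|y|$ and $s=|z|$, and call a positive function $u(r,s)$ totally positive if $\partial_r\partial_s\log u\ge0$. If a solution $u$ has this property, its linearized operator has a second symmetric eigenfunction whose quotient by the first is monotone in both $r$ and $s$, as long as the second eigenvalue is nonpositive. The Pohozaev identity provides an increasing function $Z$ such that $Zu$ is orthogonal to $u$ and to the kernel. The FKG inequality then shows that the second eigenvalue is not zero. Next we find an order relation that is preserved by the nonlinear heat flow and needs total positivity of only one of the two functions compared. It shows that the solution of least height is totally positive and has a positive second eigenvalue. It also allows every other solution to be compared with this one.

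Several ingredients are borrowed. The correlation inequality and the closure properties of total positivity are those of \cite{FKG,KR}. Monotone second eigenfunctions are familiar for attractive spin systems \cite{Nacu}, and monotone zero modes have recently been used for the Choquard equation in \cite{XZZ}. Pairing a Pohozaev weight with a monotone quotient is a standard device of the radial theory \cite{SW}. Threshold orbits and their bounds go back to \cite{NST,Giga}, and the stability of extremal equilibria is modeled on order-preserving dynamics \cite{Matano}.

The results are stated in Section~\ref{S:results}. Sections~\ref{S:prelim} and~\ref{S:TP} collect the spectral and order-theoretic tools. Section~\ref{S:second} studies the second eigenvalue, and Section~\ref{S:threshold} the extremal solutions. Uniqueness is proved in Section~\ref{S:global}, and Section~\ref{S:mass} deals with the mass.

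\section{Analytical framework and main results}\label{S:results}

\subsection{Notation and known results}

Throughout,
$$
q:=p-2,\qquad \mu:=\lambda+d>0,\qquad A:=H+\lambda,\qquad \phi_0(y):=\pi^{-d/4}e^{-|y|^2/2}.
$$
Unmarked integrals are over $\R^N$, and $\ip{\cdot}{\cdot}$ is the $L^2$ pairing, read in the form sense when necessary. We set
$$
M(v):=\int v^2,\quad I(v):=\int|v|^p,\quad J(v):=\frac12\ip{Av}{v}-\frac1pI(v),\quad \cR_\lambda(v):=\frac{\ip{Av}{v}}{\|v\|_p^2}.
$$
A function is \emph{block-radial} if it depends only on $(r,s)$, and $X_r$ is the block-radial subspace of $X$. Let $\cS_\lambda$ be the set of solutions of \eqref{E:main} in $X_r$, which we call \emph{centered}, and let $\cS:=\{(\lambda,u):u\in\cS_\lambda\}\subset\R\times X_r$.

A \emph{ground state} is a solution of \eqref{E:main} that minimizes $\cR_\lambda$ on $X\setminus\{0\}$. Ground states exist, by Steiner symmetrization in $y$ and $z$ and the compact embedding of symmetric decreasing functions in $L^p$ \cite[Lemma~3.2]{Z}. On solutions $\cR_\lambda=I^{q/p}$ and $J=\frac q{2p}I$, so the ground states are the solutions of least action.

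Let $W_p\in H^1(\R^N)$ and $V_p\in H^1(\R^m)$ be the positive radial solutions of
$$
-\Delta W_p+W_p=W_p^{p-1},\qquad -\Delta V_p+V_p=\|\phi_0\|_p^p\,V_p^{p-1}.
$$
They are unique, and the kernels of their linearizations are spanned by their first derivatives \cite{Kwong,CGNT}.

We use two earlier results. The first is \cite[Theorems~1.1 and~1.3]{CWZZ}, combined with the decay statement \cite[Lemma~2.4]{Z}.

\medskip\noindent\textbf{Theorem A.} {\itshape Problem \eqref{E:main} has no solution for $\lambda\le-d$. For $\lambda>-d$, every solution is a $z$-translate of some $u\in\cS_\lambda$, and $\partial_ru<0$ for $r>0$, $\partial_su<0$ for $s>0$.}
\medskip

The second collects Theorems~2.5 and~2.6(ii), the first part of Theorem~2.7, and Proposition~4.4 of \cite{Z}. None of these uses the Liouville condition.

\medskip\noindent\textbf{Theorem B.} {\itshape
\textup{(i)} For every compact $K\subset(-d,\infty)$, the set $\{(\lambda,u)\in\cS:\lambda\in K\}$ is compact, and its elements satisfy $u\le Ce^{-\nu(|y|^2+|z|)}$ with $C,\nu>0$ depending only on $K$.

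\textup{(ii)} If $(\lambda_n,u_n)\in\cS$ and $\lambda_n\to\infty$, then $\lambda_n^{-1/q}u_n(\cdot/\sqrt{\lambda_n})\to W_p$ in $H^1$.

\textup{(iii)} For small $\mu>0$ there is $w_\lambda\in\cS_\lambda$ such that $\mu^{-1/q}w_\lambda(y,z/\sqrt\mu)\to\phi_0(y)V_p(z)$ in $H^1$ as $\mu\to0$.}
\medskip

By interior estimates, the compactness in (i) also holds in $C^2_{\rm loc}$, and $\nabla u$ and $D^2u$ decay exponentially. Harnack's inequality on balls of radius $(1+|y|)^{-1}$ gives $|\nabla u|\le C(1+|y|)u$.

\subsection{Statement of the results}

\begin{theorem}[The ground-state branch]\label{T:branch}
Let $d,m\ge1$ and $2<p<2_N^*$. For every $\lambda>-d$, problem \eqref{E:main} has exactly one centered ground state $u_\lambda$. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the operator $H+\lambda-(p-1)u_\lambda^{p-2}$ on $L^2(\R^N)$ has Morse index one, and its kernel is spanned by $\partial_{z_1}u_\lambda,\dots,\partial_{z_m}u_\lambda$;
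\item the map $\lambda\mapsto u_\lambda$ is $C^1$ from $(-d,\infty)$ to $X_r$, and its graph $\cC$ is a connected component of $\cS$, the only one with unbounded frequencies;
\item $\partial_r\partial_s\log u_\lambda\ge0$.
\end{enumerate}
\end{theorem}

By (ii), the continuum of \cite[Theorem~2.8]{Z} coincides with $\cC$ for pure powers. It has no turning point in $\lambda$ and no bifurcation point.

\begin{theorem}[Uniqueness of positive solutions]\label{T:all}
Let $d,m\ge1$, $2<p<2_N^*$ and $\lambda>-d$. Assume one of the following:
$$
\textup{(a)}\ \min\{d,m\}=1;\qquad \textup{(b)}\ p\ge3;\qquad \textup{(c)}\ p\le2+\frac4N;\qquad \textup{(d)}\ \lambda\ge0 .
$$
Then every solution of \eqref{E:main} is a $z$-translate of $u_\lambda$. In particular, if $N\le4$, this holds for all $2<p<2_N^*$ and all $\lambda>-d$.
\end{theorem}

\begin{theorem}[Global mass slopes]\label{T:mass}
For every $\lambda>-d$,
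$$
\frac{\mathrm d}{\mathrm d\lambda}\|u_\lambda\|_2^2>0\quad\text{if }2<p\le2+\frac4N,\qquad
\frac{\mathrm d}{\mathrm d\lambda}\|u_\lambda\|_2^2<0\quad\text{if }2+\frac4m\le p<2_N^* .
$$
\end{theorem}

The consequences for orbital stability and for prescribed mass are Corollaries~\ref{C:stability} and~\ref{C:normalized}.

\section{Spectral preliminaries}\label{S:prelim}

For $u\in\cS_\lambda$ put
$$
L:=A-(p-1)u^q,\qquad L_-:=A-u^q .
$$
Both operators are self-adjoint on $D(H)=\{h\in L^2:Hh\in L^2\}$ and have essential spectrum $[\mu,\infty)$. Since $L_-u=0$ and $u>0$, we have $L_-\ge0$ and $\ker L_-=\R u$. Since $Lu=-qu^{p-1}$, the lowest eigenvalue $e_0$ of $L$ is negative. It is simple, with a block-radial eigenfunction $\Phi=\Phi_u>0$, which we normalize in $L^2$. Define
$$
e_1(u):=\inf\{\ip{Lh}{h}:h\in X_r,\ \|h\|_2=1,\ h\perp\Phi\}.
$$
If $e_1(u)\le0$, it is an eigenvalue of $L$.

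\begin{lemma}[Scaling identities]\label{L:scaling}
Let $G:=\lambda+2|y|^2$, $\xi:=x\cdot\nabla u+\frac2qu$ and $c:=1-\frac{Nq}{2p}$. Then $c>0$,
\begin{equation}\label{E:Poh}
L\xi=-2Gu,\qquad \int Gu^2=c\,I(u).
\end{equation}
The function $Z:=G-cu^q$ is strictly increasing in $r$ and in $s$, and $Zu$ is orthogonal to $u$ and to $\ker L$.
\end{lemma}

\begin{proof}
The inequality $c>0$ is equivalent to $p<2_N^*$. The function $\ell^{2/q}u(\ell x)$ solves the equation with potential $\ell^2\lambda+\ell^4|y|^2$. Differentiation at $\ell=1$ gives the first identity. Pairing it with $u$ gives
$$
-2\int Gu^2=-q\int u^{p-1}\xi=-q\Bigl(\frac2q-\frac Np\Bigr)I(u),
$$
which is the second identity and says that $Zu\perp u$. Both $Gu$ and $u^{p-1}$ lie in the range of $L$, so $Zu\perp\ker L$. The monotonicity of $Z$ follows from Theorem~A.
\end{proof}

\begin{lemma}[Odd perturbations]\label{L:odd}
Let $u\in\cS_\lambda$, and let $e$ be a unit vector in $\R^d\times\{0\}$ or in $\{0\}\times\R^m$.
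\begin{enumerate}[label=\textup{(\roman*)}]
\item If $h\in X$ vanishes on $e^\perp$, then $\ip{Lh}{h}\ge0$. The inequality is strict if $e\in\R^d\times\{0\}$ and $h\ne0$.
\item If $e_1(u)>0$, then $L$ has Morse index one, $\ker L=\operatorname{span}\{\partial_{z_j}u\}$, and $L:X_r\to X_r'$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $k=-\partial_eu$ is positive on $\{x\cdot e>0\}$ and vanishes on $e^\perp$. It satisfies $Lk=2(x\cdot e)u$ if $e$ is a confined direction, and $Lk=0$ if $e$ is free. Suppose that the bottom of the Dirichlet spectrum of $L$ on this half-space is nonpositive. Then it is a simple eigenvalue with a positive eigenfunction. Pairing this eigenfunction with $k$ gives a contradiction if $e$ is confined. If $e$ is free, it shows that the eigenvalue is $0$, with eigenfunction $k$. The opposite half-space is symmetric, so (i) follows.

Now let $h$ be an eigenfunction of $L$ with nonpositive eigenvalue, orthogonal to every $\partial_{z_j}u$. By the preceding paragraph, its odd part with respect to each $e^\perp$ vanishes. These reflections generate $O(d)\times O(m)$, so $h$ is block-radial. If $e_1(u)>0$, then $h\in\R\Phi$. Finally, $L:X_r\to X_r'$ is then an injective compact perturbation of the isomorphism $A$.
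\end{proof}

The next lemma is contained in \cite[Proposition~9.2]{Z}, where the Liouville condition is among the standing hypotheses. We recall the argument to show that the condition is not needed.

\begin{lemma}[High frequency]\label{L:high}
For large $\lambda$, the set $\cS_\lambda$ has at most one element.
\end{lemma}

\begin{proof}
Otherwise there are $\lambda_n\to\infty$ and two distinct solutions for each $n$. Rescale them as in Theorem~B(ii), and let $h_n$ be their difference, normalized in $H^1$. Then
$$
(-\Delta+1+\lambda_n^{-2}|y|^2)h_n=B_nh_n,\qquad B_n\to(p-1)W_p^q\quad\text{in }L^{p/q}.
$$
Along a subsequence $h_n\rightharpoonup h$ in $H^1$, and $1\le\int B_nh_n^2\to(p-1)\int W_p^qh^2$. Thus $h$ is a nonzero even element of the kernel of the linearization at $W_p$, which is impossible.
\end{proof}

\section{Total positivity along the heat flow}\label{S:TP}

In this section all functions are block-radial. We write $x\le x'$ if $r\le r'$ and $s\le s'$. The words \emph{increasing} and \emph{decreasing} refer to this partial order and are meant in the weak sense. A function $a$ is \emph{supermodular} if
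$$
a(r,s)+a(r',s')\ge a(r,s')+a(r',s)\qquad(r\le r',\ s\le s').
$$
A positive continuous function $h$ is \emph{totally positive}, or \TP, if $\log h$ is supermodular. Products and positive powers of \TP\ functions are \TP. If $a$ is decreasing and supermodular, then every convex increasing function of $a$ is supermodular. For continuous limits (positive ones in the case of \TP), these properties survive pointwise and $L^2$ convergence.

\subsection{The correlation inequality and the linear flow}

The next two lemmas are versions of classical facts \cite{FKG,KR}. In two variables the proofs are short. We write $\Cov_\varrho$ for the covariance under the probability measure proportional to $\varrho\,\mathrm dx$.

\begin{lemma}[FKG inequality]\label{L:FKG}
Let $\varrho\in L^1$ be \TP, and let $f,g$ be increasing, with $f,g,fg\in L^1(\varrho\,\mathrm dx)$. Then $\Cov_\varrho(f,g)\ge0$. If equality holds and $f$ is strictly increasing in one of the variables $r,s$, then $g$ is almost everywhere independent of that variable.
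\end{lemma}

\begin{proof}
First let $f$ and $g$ be bounded. Conditioning on $s$ gives
$$
\Cov_\varrho(f,g)=\mathbb E\bigl[\Cov(f,g\mid s)\bigr]+\Cov\bigl(\mathbb E[f\mid s],\mathbb E[g\mid s]\bigr).
$$
By Chebyshev's inequality for monotone functions of one variable, the first term is nonnegative. If $f$ is strictly increasing in $r$, this term vanishes only when $g$ is independent of $r$. For $s\le s'$ the ratio $\varrho(\cdot,s')/\varrho(\cdot,s)$ is increasing. The same inequality therefore shows that $\mathbb E[f\mid s]$ and $\mathbb E[g\mid s]$ increase with $s$, and then that the second term is nonnegative. The roles of $r$ and $s$ can be exchanged.

For unbounded functions the inequality follows by truncation. Since $\arctan f$ and $f-\arctan f$ are both increasing, bilinearity gives $\Cov_\varrho(f,g)\ge\Cov_\varrho(\arctan f,\arctan g)$. This reduces the equality case to bounded functions.
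\end{proof}

Let $\cE$ be the Banach space of block-radial functions in $L^2\cap C_0$.

\begin{lemma}[Linear propagation]\label{L:linear}
Let $a$ be bounded, continuous and supermodular, and let $P_t=e^{-t(A-a)}$. Let $h\in\cE$ be \TP, and let $g\in L^2$ be such that $g/h$ is increasing. Then $P_th$ is \TP\ and $P_tg/P_th$ is increasing. Moreover, $e^{-tA}$ maps bounded nonnegative decreasing functions to decreasing functions.
\end{lemma}

\begin{proof}
Let $a=0$. On block-radial functions, $e^{-tA}$ has a kernel $K(x,x')=k_1(r,r')k_2(s,s')$, obtained by averaging the Mehler and Gauss kernels over spheres. Each factor has the form $\omega(r)\omega(r')\sum_jc_j(rr')^{2j}$ with $\omega>0$ and $c_j>0$. It is a \TP\ function of its two arguments, because $\tau\mapsto\log\sum_jc_je^{2j\tau}$ is convex.

The function $e^{-tA}h$ is the composition of the three \TP\ kernels $k_1$, $h$, $k_2$, so it is \TP\ by the Cauchy--Binet formula. If $x_1\le x_2$, then $K(x_2,\cdot)/K(x_1,\cdot)$ is increasing. Apply Lemma~\ref{L:FKG} to this function and $g/h$, with $\varrho=K(x_1,\cdot)h$. The result is that $P_tg/P_th$ is no larger at $x_1$ than at $x_2$.

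The same argument applies to $h\equiv1$ and bounded $g$. It gives the last assertion, because
\begin{equation}\label{E:Mehler}
e^{-tA}1=e^{-\lambda t}(\cosh2t)^{-d/2}e^{-\frac12r^2\tanh2t}\le2^{d/2}e^{-\mu t}
\end{equation}
is decreasing. Finally, multiplication by $e^{ta/n}$ preserves total positivity and leaves quotients unchanged. The Trotter product formula gives the lemma for general $a$.
\end{proof}

\subsection{A comparison principle for the nonlinear flow}

Consider the heat flow and its linearization,
\begin{align}
\partial_tv+Av&=v^{p-1},\label{E:heat}\\
\partial_t\Psi+A\Psi&=(p-1)v^q\Psi.\label{E:linheat}
\end{align}
We use the standard local theory \cite{Henry}, extending the nonlinearity by zero for $v<0$. Data in $\cE$ generate a unique solution of \eqref{E:heat}, which continues as long as it stays bounded and obeys the comparison principle. For $T>0$, the time-$T$ map is $C^1$ from its open domain in $\cE$ to $\cE\cap X$. For nonnegative data in $\cE\cap X$,
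\begin{equation}\label{E:dissipation}
J(v(T))+\int_0^T\|\partial_tv\|_2^2\,\mathrm dt=J(v(0)).
\end{equation}

We call a triple $(v,\Psi,w)$ of positive functions in $\cE$ \emph{admissible} if
$$
v\text{ and }\Psi\text{ are }\TP,\qquad\text{and}\qquad v,\quad \frac\Psi v,\quad \frac{w-v}\Psi\quad\text{are decreasing}.
$$
Total positivity is not required of $w$.

\begin{proposition}[Invariance of admissible triples]\label{P:triple}
Let $v$ and $w$ solve \eqref{E:heat} on $[0,T]$, and let $\Psi$ solve \eqref{E:linheat}. If $(v,\Psi,w)$ is admissible at time $0$, it is admissible at time $T$.
\end{proposition}

\begin{proof}
Put $\delta=T/n$, and let $F(t)=t(1-q\delta t^q)^{-1/q}$ be the time-$\delta$ map of $\dot v=v^{p-1}$. Its derivative is $F'(t)=(1-q\delta t^q)^{-1-1/q}$. We alternate, $n$ times, the two steps
$$
(v,\Psi,w)\mapsto\bigl(F(v),F'(v)\Psi,F(w)\bigr),\qquad (v,\Psi,w)\mapsto e^{-\delta A}(v,\Psi,w).
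$$

\smallskip\noindent\emph{Step 1: convergence of the scheme.}
On bounded sets, $F(t)=t+\delta t^{p-1}+O(\delta^2)$ and $F'(t)=1+\delta(p-1)t^q+O(\delta^2)$. By Duhamel's formula and the strong continuity of $e^{-tA}$ on $C_0$, the exact solution satisfies the recursion up to an error $o(\delta)$ in $L^\infty$, uniformly on $[0,T]$. Also $\|e^{-\delta A}\|_{\infty\to\infty}\le e^{d\delta}$. The discrete Gronwall lemma shows that, for large $n$, the first and third components stay bounded, so that the scheme is defined, and that they converge uniformly. The second component solves a linear recursion with uniformly convergent coefficients, and converges as well. It therefore suffices to show that each step preserves admissibility. For the linear step this is Lemma~\ref{L:linear}.

\smallskip\noindent\emph{Step 2: the nonlinear step.}
Set $\eta=q\delta v^q$, $\sigma=\Psi/v$ and $\chi=(w-v)/\Psi$. All three are decreasing. Since $-\log(1-\eta)$ is a convex increasing function of $\log v$, the functions $F(v)$ and $F'(v)\Psi$ are \TP. The functions $F(v)$ and $F'(v)\Psi/F(v)=\sigma/(1-\eta)$ are decreasing. Finally,
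$$
\frac{F(w)-F(v)}{F'(v)\Psi}=\Gamma(\chi,\sigma,\eta):=\int_0^\chi\left(\frac{1-\eta}{1-\eta(1+\kappa\sigma)_+^q}\right)^{1+1/q}\mathrm d\kappa .
$$
The integrand is positive. It increases with $\sigma$ and $\eta$ when $\kappa>0$, and decreases with them when $\kappa<0$. Hence $\Gamma$ increases in each of its three arguments, whatever the sign of $\chi$, and it remains defined when they are lowered. So $\Gamma(\chi,\sigma,\eta)$ is a decreasing function of $x$.
\end{proof}

\section{The second eigenvalue of a totally positive solution}\label{S:second}

\subsection{Monotone eigenfunctions and exclusion of zero}

\begin{lemma}[Oscillation in two variables]\label{L:oscillation}
Let $u\in\cS_\lambda$ be \TP.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Phi$ is \TP, and $\sigma:=\Phi/u$ is decreasing and is not independent of $r$.
\item If $g\in L^2$ is block-radial and $g/\Phi$ is increasing, then so is $(e^{-tL}g)/\Phi$.
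\item If $e_1(u)\le0$, there is a block-radial eigenfunction $\varphi$ for $e_1(u)$ such that $\varphi/\Phi$ is increasing and nonconstant.
\end{enumerate}
\end{lemma}

\begin{proof}
The triple $(u,u,u)$ is admissible, hence so is $(u,e^{-tL}u,u)$. Since $e^{te_0}e^{-tL}u\to\ip u\Phi\Phi$ in $L^2$, the function $\Phi$ is \TP\ and $\sigma$ is decreasing. In particular $\Phi\le\sigma(0)u$. We also have
$$
-\Delta\sigma-2\nabla\log u\cdot\nabla\sigma=(qu^q+e_0)\sigma .
$$
If $\sigma$ were independent of $r$, evaluation at $z=0$ would make $u(y,0)$ constant. This proves (i).

The potential $(p-1)u^q$ is supermodular, so (ii) is Lemma~\ref{L:linear} with $h=\Phi$.

The functions $g=\Phi\,\mathbf 1_{\{r>r_0,\,s>s_0\}}$ span a dense subspace of the block-radial $L^2$ functions. One of them therefore has a nonzero projection $\varphi$ on the eigenspace of $e_1=e_1(u)$. By the spectral theorem,
$$
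\varphi=\lim_{t\to\infty}e^{te_1}e^{-tL}\bigl(g-\ip g\Phi\Phi\bigr).
$$
By (ii), $\varphi/\Phi$ is increasing. It is nonconstant because $\varphi\perp\Phi$.
\end{proof}

\begin{proposition}[The second eigenvalue is not zero]\label{P:nonzero}
If $u\in\cS_\lambda$ is \TP, then $e_1(u)\ne0$.
\end{proposition}

\begin{proof}
Suppose that $e_1(u)=0$. Take $\varphi\in\ker L$ from Lemma~\ref{L:oscillation}(iii) and $Z$ from Lemma~\ref{L:scaling}, and define
$$
Z_t:=\frac{e^{-tL_-}(Zu)}{u},\qquad \beta(t):=\ip{\varphi}{Z_tu}.
$$
By Lemma~\ref{L:scaling}, $\beta(0)=0$. Since $Zu\perp\ker L_-$ and $L_-\ge0$, also $\beta(t)\to0$ as $t\to\infty$.

Because $e^{-tL_-}u=u$, Lemma~\ref{L:linear} with $a=u^q$ and $h=u$ shows that $Z_t$ is increasing. Let $\varrho:=\Phi u^{p-1}$, which is \TP. From $L_-\varphi=qu^q\varphi$ we obtain
$$
\beta'(t)=-q\int\frac\varphi\Phi\,Z_t\,\varrho\qquad(t\ge0).
$$
The increasing function $\varphi/\Phi$ has mean zero with respect to $\varrho$, since $q\int\varphi u^{p-1}=-\ip{\varphi}{Lu}=0$. Lemma~\ref{L:FKG} gives $\beta'\le0$. It also gives $\beta'(0)<0$, because $Z$ is strictly increasing in both variables and $\varphi/\Phi$ is nonconstant. This contradicts $\beta(0)=\beta(\infty)=0$.
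\end{proof}

\subsection{Total positivity of arbitrary solutions}

The following result is used only for parts (a) and (b) of Theorem~\ref{T:all}.

\begin{proposition}\label{P:allTP}
If $p\ge3$ or $\min\{d,m\}=1$, then every $u\in\cS_\lambda$ is \TP.
\end{proposition}

\begin{proof}
\emph{Case 1: $p\ge3$.} The function $h=\partial_{y_1}\partial_{z_1}u$ satisfies
$$
Lh=(p-1)q\,u^{q-1}\partial_{y_1}u\,\partial_{z_1}u-2y_1\partial_{z_1}u .
$$
The right side lies in $L^2$, so $h\in X$. It is nonnegative on $\{y_1>0,z_1>0\}$, and $h$ vanishes on the boundary of this set. Testing with the negative part of $h$ on this set and using Lemma~\ref{L:odd}(i), we get $h\ge0$ there. Thus $u$ is supermodular, and so is $u^q$, because $q\ge1$. By Lemma~\ref{L:linear}, $e^{-tL_-}e^{-|x|^2}$ is \TP. It converges to a positive multiple of $u$ as $t\to\infty$.

\smallskip\noindent\emph{Case 2: $\min\{d,m\}=1$.} On $\R^N\times\R^N$ set
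$$
U:=u(y,z)u(y',z'),\qquad U^*:=u(y',z)u(y,z'),\qquad D:=U-U^*.
$$
We must show that $D\le0$ on $\Omega:=\{|y|<|y'|,\ |z|>|z'|\}$. Note that $D=0$ on $\partial\Omega$. Write
$$
b_1=u(y,z)^q,\quad b_2=u(y',z')^q,\quad b_3=u(y,z')^q,\quad b_4=u(y',z)^q .
$$
The operator $A_x+A_{x'}$ commutes with the exchange of $y$ and $y'$. Hence
$$
(A_x+A_{x'}-b_1-b_2)D=(b_1+b_2-b_3-b_4)U^*.
$$
Consider a point of $\Omega$ at which $t:=U^*/U<1$. There $b_3\ge\max\{b_1,b_2\}$, so $b_1+b_2-b_3\le b_1b_2/b_3$. Moreover $b_4=t^qb_1b_2/b_3$. Using $t(1-t^q)<q(1-t)$, we find
$$
(b_1+b_2-b_3-b_4)U^*\le t(1-t^q)\min\{b_1,b_2\}\,U<q\min\{b_1,b_2\}\,D .
$$
The function $k=D_+\mathbf 1_\Omega$ belongs to the form domain of $A_x+A_{x'}$. If $k\ne0$, testing with it gives
$$
\ip{(L_x+L_{-,x'})k}{k}<0\qquad\text{and}\qquad\ip{(L_{-,x}+L_{x'})k}{k}<0 .
$$
If $m=1$, then $k$ vanishes on the hyperplane $\{z=0\}$, and the first inequality contradicts Lemma~\ref{L:odd}(i) and $L_-\ge0$. If $d=1$, then $k$ vanishes on $\{y'=0\}$, and the second inequality is contradicted in the same way.
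\end{proof}

\section{Threshold orbits and extremal solutions}\label{S:threshold}

In this section $\lambda>-d$ is fixed. By \eqref{E:Mehler} and Duhamel's formula, there is $\delta_0>0$ such that every nonnegative solution of \eqref{E:heat} with $\|v(0)\|_\infty\le\delta_0$ is global and tends to zero uniformly. We say that a solution with these two properties \emph{decays}.

\subsection{Threshold orbits}

\begin{lemma}\label{L:threshold}
Let $h\in\cE\cap X$ be decreasing and \TP. There is a finite $\kappa_*(h)\ge\delta_0/\|h\|_\infty$ such that the solution of \eqref{E:heat} with datum $\kappa h$, $\kappa>0$, decays exactly when $\kappa<\kappa_*(h)$. The solution $v$ with datum $\kappa_*(h)h$ is global and bounded. There are $t_n\to\infty$ and $u\in\cS_\lambda$ such that
$$
v(t_n+\cdot)\to u\ \text{ locally uniformly on }\R\times\R^N,\qquad J(u)\le\inf_{t\ge0}J(v(t)).
$$
\end{lemma}

\begin{proof}
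Let $v^\kappa$ be the solution with datum $\kappa h$. Proposition~\ref{P:triple}, applied to $(\kappa h,\kappa h,\kappa h)$, shows that $v^\kappa(t)$ is decreasing. Its maximum is thus attained at the origin. By comparison and continuous dependence, the values of $\kappa$ for which $v^\kappa$ decays form an open interval $(0,\kappa_*)$.

For such $\kappa$, the bound $J(v)\ge(\frac\mu2-\frac1p\|v\|_\infty^q)\|v\|_2^2$ gives $J(v^\kappa(t))\ge0$ for large $t$, and hence for all $t$. Since $J(\kappa h)\to-\infty$ as $\kappa\to\infty$, we have $\kappa_*<\infty$. By \eqref{E:dissipation},
\begin{equation}\label{E:L2time}
\int_0^\infty\|\partial_tv^\kappa\|_2^2\,\mathrm dt\le C\qquad(0<\kappa<\kappa_*).
\end{equation}

These solutions are uniformly bounded, by the rescaling argument of \cite{Giga}. Indeed, suppose that $m_n:=\sup v^{\kappa_n}=v^{\kappa_n}(s_n,0)\to\infty$ with $\kappa_n<\kappa_*$. Local existence keeps $s_n$ away from $0$. Put $\ell_n=m_n^{-q/2}$ and
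$$
V_n(\tau,x):=m_n^{-1}v^{\kappa_n}(s_n+\ell_n^2\tau,\ell_nx).
$$
A subsequence converges locally uniformly to a solution of $\partial_\tau V=\Delta V+V^{p-1}$ on $\R\times\R^N$ with $0\le V\le V(0,0)=1$. By \eqref{E:L2time} and $p<2_N^*$,
$$
\iint|\partial_\tau V_n|^2\le Cm_n^{-2+q(N-2)/2}\longrightarrow0 .
$$
So $V$ is stationary. This contradicts the Liouville theorem of \cite{GS} if $N\ge3$, and the constancy of positive superharmonic functions if $N=2$.

Letting $\kappa\uparrow\kappa_*$, we see that $v=v^{\kappa_*}$ is global and bounded, satisfies \eqref{E:L2time}, and has $J(v(t))\ge0$. Since it does not decay, $v(t,0)>\delta_0$ for all $t$. Choose $t_n\to\infty$ with $\|\partial_tv(t_n)\|_2\to0$. The identity
\begin{equation}\label{E:PS}
\frac q{2p}\ip{Av}{v}=J(v)+\frac1p\ip{\partial_tv}{v}
\end{equation}
shows that $v(t_n)$ is bounded in $X$. By parabolic estimates and \eqref{E:L2time}, a subsequence of $v(t_n+\cdot)$ converges locally uniformly to a stationary solution $u\in X_r$ with $u(0)\ge\delta_0$. Thus $u\in\cS_\lambda$. Weak lower semicontinuity in \eqref{E:PS} gives $J(u)\le\lim J(v(t_n))=\inf_tJ(v(t))$.
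\end{proof}

\begin{lemma}[Comparison of limits]\label{L:limit}
Let $(v,\Psi,w)$ be as in Proposition~\ref{P:triple}, with admissible data and with $v,w$ global and bounded. Suppose that $t_n\to\infty$ and that $v(t_n+\cdot)\to u$, $w(t_n+\cdot)\to\tilde u$ locally uniformly, where $u,\tilde u\in\cS_\lambda$. Then $u$ is \TP\ and $(\tilde u-u)/\Phi_u$ is decreasing. If $\tilde u\ne u$, then $\tilde u(0)>u(0)$.
\end{lemma}

\begin{proof}
The function $\Psi(t_n)$ is decreasing. Hence $\Psi(t_n+\tau,x)/\Psi(t_n,0)$ is bounded for $0\le\tau\le2$, uniformly in $n$. By interior estimates, a subsequence of $\Psi(t_n+1)/\Psi(t_n,0)$ converges locally uniformly to a function $\Psi_\infty$, which is positive by the parabolic Harnack inequality. The defining inequalities of admissibility pass to the limit. They give $\Psi_\infty\le Cu$, so $\Psi_\infty\in\cE$ and $(u,\Psi_\infty,\tilde u)$ is admissible.

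By Proposition~\ref{P:triple}, $(u,e^{-tL}\Psi_\infty,\tilde u)$ is admissible for all $t$. Since $e^{te_0}e^{-tL}\Psi_\infty$ tends to a positive multiple of $\Phi_u$, the function $(\tilde u-u)/\Phi_u$ is decreasing.

The two equations give $\int u\tilde u(\tilde u^q-u^q)=0$. If $\tilde u\ne u$, then $(\tilde u-u)/\Phi_u$ is therefore positive somewhere, and hence at the origin.
\end{proof}

\subsection{The solution of least height}

\begin{proposition}\label{P:least}
There is a \TP\ solution $u_\lambda\in\cS_\lambda$ such that, for every $\tilde u\in\cS_\lambda\setminus\{u_\lambda\}$,
$$
\frac{\tilde u-u_\lambda}{\Phi_{u_\lambda}}\ \text{ is decreasing},\qquad \tilde u(0)>u_\lambda(0).
$$
\end{proposition}

\begin{proof}
For $\varepsilon>0$, the function $h=\exp(-\varepsilon\sqrt{1+|x|^2})$ is decreasing and \TP. Put $v_0=\kappa_*(h)h$ and $\Psi_0=v_0e^{-\varepsilon|x|^2}$. By Lemmas~\ref{L:threshold} and~\ref{L:limit}, it suffices to find $\varepsilon$ such that $(v_0,\Psi_0,\tilde u)$ is admissible for every $\tilde u\in\cS_\lambda$. The limit of the threshold orbit is then the required solution.

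With $f=\tilde u/v_0$, we need $\chi:=(f-1)e^{\varepsilon|x|^2}$ to be decreasing. We have
\begin{equation}\label{E:chi}
\partial_r\chi\le re^{\varepsilon|x|^2}\left[f\Bigl(\frac{\partial_r\tilde u}{r\tilde u}+3\varepsilon\Bigr)-2\varepsilon\right],
\end{equation}
and likewise for $s$. Recall that $\kappa_*(h)\ge\delta_0$. By Theorem~B(i), there is $R$, independent of $\tilde u$ and of small $\varepsilon$, such that $f\le2/3$ for $|x|\ge R$. The bracket in \eqref{E:chi} is nonpositive there.

By Theorem~A and Hopf's lemma for $-\partial_{y_1}\tilde u$ and $-\partial_{z_1}\tilde u$, the functions $-\partial_r\tilde u/(r\tilde u)$ and $-\partial_s\tilde u/(s\tilde u)$ are continuous and positive on $\R^N$. Since $\cS_\lambda$ is compact in $C^2_{\rm loc}$, they have a lower bound $c_R>0$ on $\{|x|\le R\}$ that is independent of $\tilde u$. It remains to take $3\varepsilon\le c_R$.
\end{proof}

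From now on $u_\lambda$ denotes this solution. It will be identified with the ground state in Section~\ref{S:global}.

\subsection{Extremal solutions are nondegenerate}

\begin{proposition}\label{P:extremal}
Let $u\in\cS_\lambda$ be \TP. If $u$ minimizes or maximizes the value at the origin over $\cS_\lambda$, then $e_1(u)>0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{P:nonzero}, we only have to exclude $e_1(u)<0$. Assuming this inequality, we construct solutions whose values at the origin lie on either side of $u(0)$. Let $v^{\kappa,\gamma}$ solve \eqref{E:heat} with datum $\kappa u^\gamma$. For $\gamma>0$, the function $u^\gamma$ satisfies the hypotheses of Lemma~\ref{L:threshold}.

\smallskip\noindent\emph{Step 1: the action drops below $J(u)$.}
Let $\Pi$ be the projection on the negative spectral subspace of $L$, and let $\mathcal V=\operatorname{span}\{u,u\log u\}$. Then $\Pi$ is injective on $\mathcal V$. Indeed, take $\varphi$ from Lemma~\ref{L:oscillation}(iii). If $u(a_1+a_2\log u)$ is orthogonal to $\Phi$ and $\varphi$, then $a_2\Cov_{u\Phi}(\log u,\varphi/\Phi)=0$. The covariance is negative by Lemma~\ref{L:FKG}. Hence $a_2=0$, and then $a_1=0$.

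Let $-\theta$ be the largest negative eigenvalue of $L$. The spectral theorem gives
$$
\ip{Le^{-TL}g}{e^{-TL}g}\le-\theta\|\Pi g\|_2^2+T^{-1}\|g\|_2^2 .
$$
Fix $T$ so large that the right side is negative definite on $\mathcal V$. Near $(1,1)$, the map $(\kappa,\gamma)\mapsto\kappa u^\gamma$ is $C^1$ into $\cE$. Therefore, in $X$,
$$
v^{\kappa,\gamma}(T)=u+e^{-TL}\bigl[(\kappa-1)u+(\gamma-1)u\log u\bigr]+o(|\kappa-1|+|\gamma-1|).
$$
Since $J$ is $C^2$ on $X$, with $J'(u)=0$ and $J''(u)=L$, we obtain
\begin{equation}\label{E:drop}
J(v^{\kappa,\gamma}(T))<J(u)\qquad\text{for all }(\kappa,\gamma)\ne(1,1)\text{ near }(1,1).
\end{equation}

\smallskip\noindent\emph{Step 2: $\kappa_\gamma:=\kappa_*(u^\gamma)\to1$ as $\gamma\to1$.}
For a positive solution $v$ of \eqref{E:heat}, convexity of the nonlinearity gives
$$
\frac{\mathrm d}{\mathrm dt}\ip{v-u}{\Phi}\ge|e_0|\ip{v-u}{\Phi}.
$$
If $v$ is global and bounded, this forces $\ip{v(0)-u}{\Phi}\le0$, because $\Phi\in L^1$. Thus $\kappa_\gamma\ip{u^\gamma}{\Phi}\le\ip u\Phi$, and $\limsup\kappa_\gamma\le1$.

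If $\kappa<1$, then $v=v^{\kappa,1}\le\kappa u$ by comparison, so $\partial_tv+(A-\kappa^qu^q)v\le0$. Since $A-\kappa^qu^q\ge(1-\kappa^q)\mu$, the solution tends to zero in $L^2$, and by smoothing in $L^\infty$. Decay is an open condition on the datum, so $v^{\kappa,\gamma}$ decays for $\gamma$ near $1$. Hence $\liminf\kappa_\gamma\ge1$.

\smallskip\noindent\emph{Step 3: conclusion.}
Let $\gamma\ne1$ be close to $1$, and let $\hat u_\gamma\in\cS_\lambda$ be the limit given by Lemma~\ref{L:threshold} for $h=u^\gamma$. By Step~2 and \eqref{E:drop}, $J(\hat u_\gamma)<J(u)$. In particular $\hat u_\gamma\ne u$. If $\gamma>1$, the triple $(u,u,\kappa_\gamma u^\gamma)$ is admissible, and Lemma~\ref{L:limit} gives $\hat u_\gamma(0)>u(0)$. If $\gamma<1$, the triple $(\kappa_\gamma u^\gamma,\kappa_\gamma u^\gamma,u)$ is admissible, and the same lemma gives $\hat u_\gamma(0)<u(0)$. So $u(0)$ is neither maximal nor minimal.
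\end{proof}

\section{The global branch and uniqueness}\label{S:global}

\subsection{Regularity of the branch}

By Propositions~\ref{P:least} and~\ref{P:extremal},
\begin{equation}\label{E:gap}
e_1(u_\lambda)>0\qquad\text{for every }\lambda>-d .
\end{equation}

\begin{lemma}\label{L:curve}
The map $\lambda\mapsto u_\lambda$ is $C^1$ into $X_r$. Its graph $\cC$ is open and closed in $\cS$.
\end{lemma}

\begin{proof}
The map $(\lambda,u)\mapsto(H+\lambda)u-u_+^{p-1}$ is $C^1$ from $(-d,\infty)\times X_r$ to $X_r'$. Its zeros with $u\ne0$ are the elements of $\cS$. Fix $\lambda_0$. By \eqref{E:gap}, Lemma~\ref{L:odd}(ii) and the implicit function theorem, $\cS$ coincides near $(\lambda_0,u_{\lambda_0})$ with a $C^1$ graph $\lambda\mapsto g_\lambda$.

Let $\lambda_n\to\lambda_0$. By Theorem~B(i), a subsequence of $u_{\lambda_n}$ converges, in $X$ and locally uniformly, to some $u\in\cS_{\lambda_0}$. Since $u_{\lambda_n}(0)\le g_{\lambda_n}(0)\to u_{\lambda_0}(0)$, Proposition~\ref{P:least} gives $u=u_{\lambda_0}$. Thus $u_\lambda$ is continuous at $\lambda_0$, and $u_\lambda=g_\lambda$ nearby.
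\end{proof}

\subsection{An integral comparison}

Write $u=u_\lambda$, and for a function $F$ of at most polynomial growth put
$$
[F]:=\frac{\int Fu\Phi}{\int u\Phi}.
$$

\begin{lemma}\label{L:integral}
Let $\tilde u\in\cS_\lambda\setminus\{u\}$. If $F$ is increasing and has at most polynomial growth, then
\begin{equation}\label{E:integral}
\int F(\tilde u^2-u^2)\le[F]\bigl(M(\tilde u)-M(u)\bigr).
\end{equation}
Moreover,
\begin{equation}\label{E:convex}
\int u^q(\tilde u^2-u^2)<\frac2p\bigl(I(\tilde u)-I(u)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The functions $\chi=(\tilde u-u)/\Phi$ and $\sigma=\Phi/u$ are decreasing, and
$$
\frac{\tilde u^2-u^2}{u\Phi}=2\int_0^\chi(1+\kappa\sigma)_+\,\mathrm d\kappa .
$$
The right side increases with $\chi$ and with $\sigma$, so it is a decreasing function of $x$. Lemma~\ref{L:FKG} with $\varrho=u\Phi$ gives \eqref{E:integral}. Inequality \eqref{E:convex} follows from the strict convexity of $t\mapsto t^{p/2}$.
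\end{proof}

\begin{lemma}\label{L:meanG}
We have $[G]\le c\,[u^q]$. If $\lambda\ge0$ or $p\le2+4/N$, then $[G]\ge0$.
\end{lemma}

\begin{proof}
The function $Z$ is increasing with $\int Zu^2=0$, and $\sigma$ is decreasing. Lemma~\ref{L:FKG} with $\varrho=u^2$ gives $\int Zu\Phi\le0$, which is the first claim. The second is evident for $\lambda\ge0$. In general, \eqref{E:Poh} and an integration by parts give
$$
\frac2{|e_0|}\int Gu\Phi=\int\xi\Phi=\Bigl(\frac2q-\frac N2\Bigr)\int u\Phi-\frac12\int u^2\,x\cdot\nabla\sigma .
$$
Since $x\cdot\nabla\sigma\le0$, this is nonnegative when $q\le4/N$.
\end{proof}

\subsection{Proofs of the uniqueness theorems}

\begin{proof}[Proof of Theorem~\ref{T:branch}]
For the solutions $u_\lambda$ of Proposition~\ref{P:least}, statement (i) follows from \eqref{E:gap} and Lemma~\ref{L:odd}, and statement (ii) from Lemmas~\ref{L:curve} and~\ref{L:high}. Statement (iii) is total positivity. It remains to show that no other element of $\cS_\lambda$ is a ground state.

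Let $\Lambda$ be the set of frequencies at which this fails. It is bounded above by Lemma~\ref{L:high}. It is closed in $(-d,\infty)$ by Theorem~B(i), because $\cS\setminus\cC$ is closed in $\cS$ and the concave function $\lambda\mapsto\inf\cR_\lambda$ is continuous. Suppose that $\Lambda\ne\emptyset$. Let $\lambda_1=\max\Lambda$ and $u=u_{\lambda_1}$, and let $\tilde u\ne u$ be a centered ground state at $\lambda_1$.

For $\lambda>\lambda_1$, the solution $u_\lambda$ is a ground state. By continuity so is $u$, and therefore $I(\tilde u)=I(u)$. Subtracting the inequalities
$$
\cR_\lambda(u_\lambda)\le\cR_\lambda(\tilde u),\qquad \cR_{\lambda_1}(u_\lambda)\ge\cR_{\lambda_1}(\tilde u)
$$
gives $M(u_\lambda)/\|u_\lambda\|_p^2\le M(\tilde u)/\|\tilde u\|_p^2$. Letting $\lambda\downarrow\lambda_1$, we find $M(u)\le M(\tilde u)$. On the other hand, Lemma~\ref{L:integral} with $F=-u^q$ gives
$$
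[u^q]\bigl(M(\tilde u)-M(u)\bigr)\le\int u^q(\tilde u^2-u^2)<0 .
$$
This contradiction shows that $\Lambda$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:all}]
\emph{Cases \textup{(a)} and \textup{(b)}.} The set of $\lambda$ for which $\cS_\lambda\ne\{u_\lambda\}$ is closed in $(-d,\infty)$ and bounded above, as in the previous proof. Suppose that it has a largest element $\lambda_1$. Choose $\hat u$ maximizing the value at the origin over the compact set $\cS_{\lambda_1}$. Then $\hat u\ne u_{\lambda_1}$ by Proposition~\ref{P:least}. By Propositions~\ref{P:allTP} and~\ref{P:extremal}, $e_1(\hat u)>0$. The implicit function theorem continues $\hat u$ to solutions outside $\cC$ with $\lambda>\lambda_1$, which is a contradiction.

\smallskip\noindent\emph{Cases \textup{(c)} and \textup{(d)}.} Let $u=u_\lambda$, and suppose that $\tilde u\in\cS_\lambda\setminus\{u\}$. By Theorem~\ref{T:branch}, $\Delta I:=I(\tilde u)-I(u)>0$. By Lemma~\ref{L:meanG}, $\tau:=[G]/[u^q]$ lies in $[0,c]$. Hence $F=G-\tau u^q$ is increasing, and $[F]=0$. Apply \eqref{E:Poh} to both solutions, and then Lemma~\ref{L:integral}:
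$$
c\,\Delta I=\int G(\tilde u^2-u^2)\le\tau\int u^q(\tilde u^2-u^2)\le\frac{2c}p\,\Delta I .
$$
This is impossible, since $p>2$ and $c>0$.

Finally, if $N\le4$, then $2+4/N\ge3$, so (b) or (c) holds.
\end{proof}

\begin{remark}[The remaining range]\label{R:left}
Theorem~\ref{T:all} does not cover the case in which
$$
d\ge2,\qquad m\ge2,\qquad 2+\frac4N<p<\min\{3,2_N^*\},\qquad -d<\lambda<0
$$
hold simultaneously. Theorem~\ref{T:branch} is valid there, but we have not excluded positive solutions of higher action lying on other components of $\cS$. By the proof of cases (a) and (b), it would suffice to extend Proposition~\ref{P:allTP} to this range.
\end{remark}

\section{Mass slopes, orbital stability, and prescribed mass}\label{S:mass}

\begin{proof}[Proof of Theorem~\ref{T:mass}]
Write $u=u_\lambda$ and $\dot u=\partial_\lambda u_\lambda$. Then $L\dot u=-u$, and the derivative of the mass is $2\ip u{\dot u}$.

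\smallskip\noindent\emph{The case $p\le2+4/N$.} Put $u^\perp=u-\ip u\Phi\Phi$. By \eqref{E:gap},
$$
\frac{\dot u}\Phi=-\frac{\ip u\Phi}{e_0}-\int_0^\infty\frac{e^{-tL}u^\perp}\Phi\,\mathrm dt .
$$
By Lemma~\ref{L:oscillation}, the integrand is increasing in $x$ for each $t$, so $\dot u/\Phi$ is decreasing. If $\dot u/\Phi$ were independent of $r$, the same would hold for the integrand at almost every $t$. Letting $t\to0$ would then contradict Lemma~\ref{L:oscillation}(i). Since $G$ is strictly increasing in $r$, Lemma~\ref{L:FKG} with $\varrho=u\Phi$ and \eqref{E:Poh} give
$$
[G]\ip u{\dot u}>\int Gu\dot u=-\frac12\ip{\xi}{L\dot u}=\frac12\Bigl(\frac2q-\frac N2\Bigr)M(u)\ge0 .
$$
By Lemma~\ref{L:meanG}, $[G]\ge0$. Hence $\ip u{\dot u}>0$.

\smallskip\noindent\emph{The case $p\ge2+4/m$.} We use the mass-preserving dilation in $z$, as in \cite{Ohta}. Let $\zeta=z\cdot\nabla_zu+\frac m2u$, so that $\zeta\perp u$. We have $L(z\cdot\nabla_zu)=-2\Delta_zu$, and pairing with $u$ gives $\|\nabla_zu\|_2^2=\frac{mq}{2p}I(u)$. Consequently
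$$
L\zeta=-2\Delta_zu-\frac{mq}2u^{p-1},\qquad \ip{L\zeta}\zeta=\Bigl(2-\frac{mq}2\Bigr)\|\nabla_zu\|_2^2\le0 .
$$
Suppose that $\ip u{\dot u}\ge0$. Then $\ip{L\dot u}{\dot u}\le0$ and $\ip{L\dot u}\zeta=0$, so the form of $L$ is nonpositive on $\operatorname{span}\{\dot u,\zeta\}$. By \eqref{E:gap}, this space is one-dimensional. Hence $L\zeta\in\R u$ and $\ip{L\zeta}\zeta=0$. It follows that $mq=4$ and
\begin{equation}\label{E:separated}
-\Delta_zu+Cu=u^{p-1}
\end{equation}
for some constant $C$. Comparing with \eqref{E:main}, we see that $u(\cdot,z)$ is a positive eigenfunction of $-\Delta_y+|y|^2$. Thus $u=\phi_0(y)g(z)$, which is incompatible with \eqref{E:separated} because $\phi_0^q$ is not constant.
\end{proof}

For the dynamics we assume, as in \cite[hypothesis (D)]{Z}, that the equation $i\partial_t\psi=H\psi-|\psi|^{p-2}\psi$ is locally well posed in the complex energy space, conserves mass and energy, and has the regularity required by the theory of Grillakis, Shatah and Strauss \cite{GSS}. For pure powers this is the usual Cauchy theory; see \cite[Remark~2.1]{Z}.

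\begin{corollary}[Stability at every frequency]\label{C:stability}
Under this assumption, for every $\lambda>-d$, the standing wave $e^{i\lambda t}u_\lambda$ is orbitally stable modulo phase and $z$-translations if $p\le2+4/N$, and orbitally unstable if $p\ge2+4/m$.
\end{corollary}

\begin{proof}
By Theorem~\ref{T:branch} and $\ker L_-=\R u_\lambda$, the Hessian of the action has Morse index one, and zero is an isolated eigenvalue whose eigenspace is spanned by $iu_\lambda$ and the $\partial_{z_j}u_\lambda$. For a $C^1$ branch with these properties, a positive mass slope implies stability and a negative one implies instability \cite{GSS}, \cite[Lemma~9.5]{Z}. Apply Theorem~\ref{T:mass}.
\end{proof}

The range $2+4/m\le p<2_N^*$ is nonempty only for $d=1$. There the instability of ground states, by blow-up, is due to Ohta \cite{Ohta}. By Theorem~\ref{T:all}(a), his result applies to all positive solutions.

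\begin{corollary}[Prescribed mass]\label{C:normalized}
For $a>0$, let $n(a)$ be the number of pairs $(\lambda,u)\in\R\times X$ that solve \eqref{E:main} with $\|u\|_2^2=a$, counted modulo translations in $z$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $p<2+4/N$ or $p>2+4/m$, then $n(a)=1$ for every $a>0$.
\item If $p=2+4/N$, then $n(a)=1$ for $a<\|W_p\|_2^2$, and $n(a)=0$ otherwise.
\item If $p=2+4/m$, then $n(a)=1$ for $a<\|V_p\|_2^2$, and $n(a)=0$ otherwise.
\item If $2+4/N<p<2+4/m$, and if $\min\{d,m\}=1$ or $p\ge3$, then $a_*:=\max_\lambda\|u_\lambda\|_2^2$ exists. In this case $n(a)\ge2$ for $a<a_*$, $n(a_*)\ge1$, and $n(a)=0$ for $a>a_*$.
\end{enumerate}
\end{corollary}

\begin{proof}
In each case Theorem~A and Theorem~\ref{T:all} show that the solutions are exactly the translates of the $u_\lambda$, $\lambda>-d$. In particular $u_\lambda$ is the solution in Theorem~B(iii). Parts (ii) and (iii) of Theorem~B therefore give
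$$
M(u_\lambda)\sim\mu^{\frac2q-\frac m2}\|V_p\|_2^2\quad(\mu\to0),\qquad
M(u_\lambda)\sim\lambda^{\frac2q-\frac N2}\|W_p\|_2^2\quad(\lambda\to\infty).
$$
Statements (i)--(iii) follow from Theorem~\ref{T:mass}. In (iv), the mass is continuous and tends to zero at both ends.
\end{proof}

Part (iii) contains the cubic disk-shaped model $(d,m,p)=(1,2,4)$, and part (iv) the cubic cigar-shaped model $(2,1,4)$ of \cite{BBJV}. In the range $2+4/N<p<2+4/m$ we do not know whether the mass has only one critical point along $\cC$. If it does, then $n(a)=2$ for every $a<a_*$ in (iv).

\end{document}
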